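\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\RQP}{\mathsf{RQP}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\THR}{\mathsf{THR}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Worst-case hardness of learning DNF by small-depth circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study PAC learning of DNF formulas when the learner may output any small-depth circuit. Earlier $\NP$-hardness results for this problem either restrict the hypothesis to two layers or require it to be almost as small as the target.

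We prove that for every constant $d$, unless $\NP$ has randomized quasipolynomial-time algorithms, monotone DNFs cannot be even weakly learned by polynomial-size depth-$d$ circuits, or by linear thresholds of such circuits. Under the same assumption, depth-$d$ circuits cannot weakly learn conjunctions with a vanishing amount of adversarial noise.

Both results come from an encoding of bits that depends on a 3-CNF formula. If the formula is satisfiable, one OR gate decodes. If it is not, a depth-$d$ circuit learns no more about the message than a shallow decision tree would. Our main tool is a switching lemma whose hypothesis is supplied by the soundness of a PCP.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

The question of whether DNF formulas can be learned efficiently is as old as the PAC model~\cite{Val84}. The answer is believed to be no, and one would like to derive this from the hardness of $\NP$. The difficulty is that a learner need not output a DNF, and a richer kind of hypothesis can make a hard problem easy. Pitt and Valiant~\cite{PV88} showed that learning $2$-term DNFs by $2$-term DNFs is $\NP$-hard, although learning them by CNFs is easy. For general DNFs, the subexponential algorithm of Klivans and Servedio~\cite{KS04} outputs a linear threshold of conjunctions.

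Hardness results have therefore been proved one hypothesis class at a time. Alekhnovich, Braverman, Feldman, Klivans and Pitassi~\cite{ABFKP08} showed that, unless $\NP=\RP$, DNFs cannot be learned by DNFs of any polynomial size, or by ORs of halfspaces. Feldman~\cite{Fel09} extended the result for DNF hypotheses to learners with membership queries. Khot and Saket~\cite{KS08} proved that $2$-term DNFs cannot be weakly learned by DNFs with constantly many terms, and Ghoshal and Saket~\cite{GS21} strengthened this to arbitrary functions of constantly many halfspaces. All of these hypotheses have two layers. For more general targets, Hirahara~\cite{Hir22} proved $\NP$-hardness against arbitrary programs, provided that they exceed the size of the target by only a subpolynomial factor. Recently, Cavalar, de Rezende, Gray and Santhanam~\cite{CRGS26} allowed a superpolynomial gap in size for monotone formulas learned by monotone circuits, under the randomized exponential time hypothesis.

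With no restriction on the hypothesis, DNFs are known to be hard to learn under average-case and cryptographic assumptions~\cite{DSS16,DV21,Var26}. Applebaum, Barak and Xiao~\cite{ABX08} showed that such hardness cannot be based on $\NP$ by a Karp reduction unless the polynomial hierarchy collapses. Some restriction thus seems necessary, and the question is how weak it can be.

\paragraph{Our main result.} The natural class beyond two layers is $\AC$. To our knowledge, it was open whether learning DNFs is $\NP$-hard even for polynomial-size hypotheses of depth three. We settle the question for every constant depth, under randomized quasipolynomial-time reductions. Write $\RQP=\mathsf{RTIME}(2^{\polylog n})$, and write $\THR\circ\AC_d$ for linear thresholds, with arbitrary weights, of depth-$d$ circuits.

\begin{theorem}\label{thm:dnf}
Fix $d\ge1$ and $\gamma>0$, and let $c=5^{-(d+2)}$. Unless $\NP\subseteq\RQP$, no quasipolynomial-time algorithm learns $N$-term monotone DNFs over $N$ variables to error $\frac12-\gamma$ using $\THR\circ\AC_d$ hypotheses of size
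\[ N^{(\log N)^c}. \]
For $\AC_d$ hypotheses, this holds even with $\gamma=N^{-(\log N)^c}$.
\end{theorem}

In particular, no polynomial-time learner for DNFs has constant-depth hypotheses. The theorem also covers polynomial threshold functions with polynomially many monomials of any degree, decision lists whose tests are constant-depth circuits, and the weighted majorities that boosting produces from constant-depth weak hypotheses. It is incomparable with~\cite{ABFKP08}, where the assumption is weaker and the threshold gates sit at the bottom of the hypothesis.

\paragraph{Noisy conjunctions.} In the agnostic model, the labels only approximately agree with a target. Weakly learning a noisy conjunction is known to be $\NP$-hard when the hypothesis is a bounded-width CNF~\cite{KS08}, a halfspace~\cite{FGRW12}, or a function of constantly many halfspaces~\cite{GS21}. Here too we handle every constant depth.

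\begin{theorem}\label{thm:agnostic}
Fix $d\ge1$, and let $c=5^{-(d+2)}$ and $\eps=2^{-(\log N)^{3/4}}$. Unless $\NP\subseteq\RQP$, no quasipolynomial-time algorithm has the following guarantee. Given examples from any distribution on $\zo^N\times\zo$ on which some monotone conjunction has error at most $\eps$, with probability at least $2/3$ it outputs a depth-$d$ circuit of size at most $N^{(\log N)^c}$ and error at most $\frac12-\eps$.
\end{theorem}

\paragraph{A depth hierarchy that a witness collapses.} Depth hierarchy theorems are proved by composing many layers of a simple function and showing that a random restriction removes one layer from the function and one from the circuit~\cite{Has86,HRST17}. We follow this plan with a function that costs a layer only when a given 3-CNF formula $\Phi$ is unsatisfiable.

From $\Phi$ we build two distributions, $\D_0$ and $\D_1$. If $\Phi$ is satisfiable, then the OR of a certain set of coordinates, determined by a satisfying assignment, tells them apart. If $\Phi$ is unsatisfiable, then no narrow DNF can accept $\D_1$ without also accepting $\D_0$ noticeably often. We encode a bit using these distributions, encode each bit of the result again, and repeat $d$ times. In the satisfiable case the $d$ layers of ORs merge into a single OR. In the unsatisfiable case each layer of the encoding uses up a layer of any circuit that tries to decode it.

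The result is a form of witness encryption~\cite{GGSW13} that is unconditionally secure against depth-$d$ circuits. Using such encodings to prove hardness of learning is in the spirit of Hirahara's use of secret sharing~\cite{Hir22}.

\paragraph{Switching lemmas from PCP soundness.} The usual proofs of switching lemmas~\cite{Has86,HRST17} examine the first surviving term of a DNF, and compare the probability that its variables are left free with the probability that they are fixed. For our distributions, a comparison made term by term looks the same whether or not $\Phi$ is satisfiable. The soundness of the PCP gives only an inequality for each DNF \emph{as a whole}. Our main technical result (Theorem~\ref{thm:switch}) is that this inequality suffices for a switching lemma with exponential tails. Its proof replaces samples of $\D_1$ by samples of $\D_0$, one at a time, until H{\aa}stad's lemma applies.

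The inequality holds only up to a width $w$ that we choose, and the length of the gadget grows exponentially with $w$. We can afford this because the layers have very different sizes. An inner layer with a huge fan-in reduces the circuit to a very small width, so the next layer needs only a small $w$. Unbalanced fan-ins are used to a similar effect by Chen, Oliveira, Servedio and Tan~\cite{COST16}.

\section{Definitions}

Logarithms are to base two. Throughout, $d$ is a fixed constant, and $\Phi$ is a 3-CNF formula whose size $\nu$ is sufficiently large in terms of $d$.

\subsection{Circuits, DNFs and Decision Trees}

A \emph{circuit} consists of unbounded fan-in AND and OR gates, with literals and constants as inputs. Its \emph{size} is its number of gates. The \emph{depth} of a gate is the largest number of gates on a path from an input that ends at that gate. An $\AC_d$ hypothesis is a circuit whose gates have depth at most $d$. A $\THR\circ\AC_d$ hypothesis of size $S$ tests whether an affine combination of the inputs and gates of such a circuit of size $S$ is positive.

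A DNF has \emph{width $w$} if each term has at most $w$ literals. We write $\DT(f)$ for the least depth of a decision tree for $f$. If $\DT(f)\le w$, then $f$ and $\neg f$ are width-$w$ DNFs, and $f$ is a real polynomial of degree at most $w$. If at some input there are $t$ disjoint sets of coordinates such that flipping any one set changes $f$, then $\DT(f)\ge t$.

A \emph{projection} is a map between Boolean cubes in which every output bit is a constant or a literal. Composing with a projection increases neither decision tree depth nor DNF width.

\subsection{Learning}

The \emph{error} of $h$ on a distribution of labeled examples $(x,b)$ is $\Pr[h(x)\ne b]$. An algorithm \emph{learns a class to error $\alpha$} if the following holds for every $f$ in the class and every distribution of $x$. Given independent examples $(x,f(x))$, with probability at least $2/3$ it outputs a hypothesis of error at most $\alpha$. Weights are written in binary, so a hypothesis can be evaluated in time polynomial in its length.

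\subsection{Two-Prover Games}

A \emph{game} consists of a list $E$ of question pairs, an answer set $\Sigma$, and a set of accepted answer pairs for each entry of $E$. The referee picks an entry uniformly at random and sends one question to each prover. The \emph{value} is the largest acceptance probability that the provers can achieve without communicating. We use the PCP theorem together with parallel repetition.

\begin{fact}[\cite{AS98,ALMSS98,Raz98}]\label{fact:pcp}
Given $\Phi$ and $\delta\in(0,\frac12]$, one can construct in time $\nu^{O(\log(1/\delta))}$ a game that has value $1$ if $\Phi$ is satisfiable and value at most $\delta$ otherwise.
\end{fact}

\section{Our Gadget and Its Random Projections}

\subsection{Dominated pairs}

The following property is all that we will need from the unsatisfiable case.

\begin{definition}[Domination]
A pair $(\D_0,\D_1)$ of distributions on $\zo^n$ is \emph{$(w,K,\eta)$-dominated} if every width-$w$ DNF $\varphi$ satisfies
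\[ \Pr_{\D_1}[\varphi=1]\le K\cdot\Pr_{\D_0}[\varphi=1]+\eta. \]
\end{definition}

\begin{lemma}[Gadget]\label{lem:gadget}
Given $\Phi$, an integer $w\ge1$ and $\eps\in(0,\frac12]$, there are distributions $\D_0,\D_1$ on $\zo^n$ with the properties below. Both $n$ and the time to sample them\footnote{With fair coins, sampling is accurate up to statistical distance $2^{-\nu}$. We ignore this error, since our reductions draw only $2^{\polylog\nu}$ samples.} are at most $\nu^{O(w^3\log(1/\eps))}$.
\begin{enumerate}
\item If $\Phi$ is satisfiable, there is a set $T\subseteq[n]$ such that $\bigvee_{\ell\in T}x_\ell$ equals $1$ with probability $1$ under $\D_1$, and with probability at most $\eps$ under $\D_0$.
\item If $\Phi$ is unsatisfiable, then $(\D_0,\D_1)$ is $(w,16w^2,\eps)$-dominated.
\end{enumerate}
\end{lemma}

The construction starts from the reduction of label cover to monotone satisfiability and red-blue set cover~\cite{DS04,CDKM00}. That reduction by itself defeats only width one. To defeat width $w$ we use $w+1$ provers, no two of whom can be consistent, as in Feige's work on set cover~\cite{Fei98}.

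Let $R=\lceil\eps^{-w}\rceil$, and take the game of Fact~\ref{fact:pcp} with
\[ \delta=\frac{\eps}{((w+1)\,wR)^2}. \]
Every pair $i<j$ of the $w+1$ provers plays its own copy of this game. A \emph{test} $e$ chooses an entry of $E$ for every pair. A \emph{transcript} $\tau$ for $e$ chooses an accepted answer pair for each of these entries. Let $q_i(e)$ be the tuple of $w$ questions that prover $i$ receives, and let $a_i(\tau)\in\Sigma^w$ be its tuple of answers. There is one variable $x_{e,\tau}$ for each test $e$ and each transcript $\tau$ for $e$. Since $\log(1/\delta)=O(w\log(1/\eps))$ and there are $O(w^2)$ pairs, the bounds on length and time follow.

\begin{framed}
\noindent\textbf{Distribution $\D_1$.} Choose a uniformly random test $e$. Set all the variables of $e$ to $1$, and all others to $0$.

\medskip
\noindent\textbf{Distribution $\D_0$.}
\begin{enumerate}
\item Choose a prover $i$ and a test $e^*$ uniformly at random, and let $q=q_i(e^*)$.
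\item Form $A\subseteq\Sigma^w$ by including each element independently with probability $\eps$.
\item Make each test $e$ with $q_i(e)=q$ \emph{active} independently with probability $1/(2w)$. No other test is active.
\item Set $x_{e,\tau}=1$ if and only if $e$ is active and $a_i(\tau)\in A$.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Suppose that $\Phi$ is satisfiable. Playing a perfect strategy in every copy of the game gives a transcript $\tau_e$ for each test $e$, and $a_i(\tau_e)$ depends only on $i$ and $q_i(e)$. Let $T$ consist of the variables $x_{e,\tau_e}$. A sample of $\D_1$ always sets one of them to $1$. A sample of $\D_0$ does so only if $A$ contains the strategy's answer to $(i,q)$, which has probability $\eps$.

Now suppose that $\Phi$ is unsatisfiable, and let $\varphi$ be a width-$w$ DNF. Let $E_0$ be the set of tests whose $\D_1$-string satisfies $\varphi$. For each $e\in E_0$, fix a term $C_e$ that this string satisfies. The positive literals of $C_e$ are variables $x_{e,\tau}$, where $\tau$ ranges over a set $P_e$ of at most $w$ transcripts. Its negative literals belong to at most $w$ tests, all different from $e$. Put
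\[ A_i(e)=\{a_i(\tau):\tau\in P_e\}. \]
For a prover $i$ and a question $q$, consider the sets $A_i(e)$ with $e\in E_0$ and $q_i(e)=q$. Call $(i,q)$ \emph{heavy} if one of these sets is empty or $R$ of them are pairwise disjoint. Otherwise call it \emph{light}.

\medskip\noindent\textbf{Heavy questions.} Suppose that $\D_0$ chooses a heavy $(i,q)$. With probability at least $1-(1-\eps^w)^R\ge\frac12$, the set $A$ contains one of the sets $A_i(e)$ under consideration. Fix such an $e$ as a function of $A$. The term $C_e$ is then satisfied if $e$ is active and the tests of its negative literals are not. This has probability at least $\frac1{2w}(1-\frac1{2w})^w\ge\frac1{4w}$. Therefore
\begin{equation}\label{eq:heavy}
\Pr_{\D_0}[\varphi=1]\ \ge\ \frac1{8w(w+1)}\sum_{i=1}^{w+1}\Pr_e\big[(i,q_i(e))\text{ is heavy}\big].
\end{equation}

\noindent\textbf{Light questions.} For light $(i,q)$, let $L_{i,q}$ be the union of a maximal pairwise disjoint subfamily of the sets under consideration. It has size at most $wR$, and it meets every one of those sets. For heavy $(i,q)$, let $L_{i,q}$ be empty.

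Suppose that $e\in E_0$ and that all $w+1$ of its questions are light. Then each prover $i$ has some $\tau\in P_e$ with $a_i(\tau)\in L_{i,q_i(e)}$. Since $|P_e|\le w$, two provers share a transcript. That is, for some $i<j$,
\begin{equation}\label{eq:pair}
\text{some transcript $\tau$ for $e$ has } a_i(\tau)\in L_{i,q_i(e)}\text{ and }a_j(\tau)\in L_{j,q_j(e)}.
\end{equation}
Fix $i<j$, and fix the entries of $e$ for all other pairs. Provers $i$ and $j$ can play their copy of the game as follows: each takes a random element of its list, if the list is nonempty, and returns the coordinate for this copy. Whenever~\eqref{eq:pair} holds, they win with probability at least $(wR)^{-2}$. Hence~\eqref{eq:pair} holds for at most a $\delta(wR)^2$ fraction of the tests.

Summing over pairs, at most an $\eps$ fraction of all tests lie in $E_0$ and have only light questions. Together with~\eqref{eq:heavy}, this gives
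\[ \Pr_{\D_1}[\varphi=1]=\Pr_e[e\in E_0]\le\eps+8w(w+1)\Pr_{\D_0}[\varphi=1]\le\eps+16w^2\Pr_{\D_0}[\varphi=1].\qedhere \]
\end{proof}

\subsection{Random projections}

To encode a bit, we hide one sample that depends on it among many samples of $\D_0$.

\begin{definition}[Random projection]\label{def:proj}
Let $\D_0,\D_1$ be distributions on $\zo^n$. The \emph{random projection with spread $F$} is the following random map $\rho:\zo^M\to\zo^{MFn}$. The output has $M$ \emph{groups}, each made of $F$ \emph{blocks} of $n$ bits. Independently, draw $a_\beta\sim\D_0$ and $b_\beta\sim\D_1$ for every block $\beta$, and choose one uniformly random \emph{live} block in every group. Block $\beta$ of $\rho(y)$ is $b_\beta$ if $\beta$ is the live block of group $j$ and $y_j=1$. Otherwise it is $a_\beta$.
\end{definition}

Once its coins are fixed, $\rho$ is a projection. Different input bits are encoded with independent coins.

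\section{The Encoding}\label{sec:encoding}

We now state our switching lemma. Its proof is in Section~\ref{sec:switch}.

\begin{theorem}[Switching lemma]\label{thm:switch}
Let $w,k,K\ge1$ be integers and let $F\ge2$ be a power of two with
\[ \sqrt F\ge1000\,Kw^2k\log F. \]
Let $(\D_0,\D_1)$ be $(w,K,F^{-2})$-dominated, and let $\rho$ be its random projection with spread $F$ on $M\le F$ input bits. Then every width-$w$ DNF $\varphi$ satisfies
\[ \Pr_\rho[\DT(\varphi\circ\rho)\ge k]\le F^{-k/2}. \]
\end{theorem}

Let $g$ be the least power of two with $g\ge\log\nu$, and set
\[ u=g^{5^d},\qquad S=2^{u^5},\qquad M=2^{u^4/2},\qquad k=4u. \]
In the next statement and in Section~\ref{sec:learning}, these symbols have these values. Note that $S=2^{\polylog\nu}$.

\begin{theorem}[Encoding]\label{thm:encoding}
Given $\Phi$, one can sample in time $2^{\polylog\nu}$ a random projection $\Enc:\zo^M\to\zo^N$, where $M\le N\le S^{O(1/g)}$. It has the form $\Enc(y)=(x^1,\dots,x^M)$, where each $x^j$ is produced from $y_j$ by the same procedure with independent coins. Moreover:
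\begin{enumerate}
\item If $\Phi$ is satisfiable, there is an OR of variables, $\Dec$, such that $\Dec(x^j)=1$ always when $y_j=1$, and $\Pr[\Dec(x^j)=1]\le d/M^2$ when $y_j=0$.
\item If $\Phi$ is unsatisfiable, then for every depth-$d$ circuit of size at most $S$, with probability at least $1-1/S$ every gate $G$ satisfies $\DT(G\circ\Enc)<k$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:encoding}}

\noindent\textbf{Overview.} We compose $d$ random projections. Level $1$ is adjacent to the circuit and level $d$ is adjacent to the message. Two constraints govern the parameters. Level $i$ leaves decision trees of depth about $(\log S)/\log F_i$, and level $i+1$ must be dominated up to that width. Also, the error of level $i$ must survive a union bound over everything that the outer levels produce. Both constraints can be met when the spreads decrease quickly with $i$.

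\medskip\noindent\textbf{Parameters.} Define
\[ \lambda_i=\frac{u^5}{g^{5^i}}\quad(0\le i\le d),\qquad F_i=2^{\lambda_i}\quad(1\le i\le d),\qquad w_i=4g^{5^{i-1}}\quad(1\le i\le d+1). \]
Then $M=\sqrt{F_d}$ and $w_{d+1}=k$, and
\begin{equation}\label{eq:S2}
F_i^{\,w_{i+1}/2}=S^2.
\end{equation}
At level $i$, use Lemma~\ref{lem:gadget} with width $w_i$ and $\eps=F_i^{-2}$, and let $n_i$ be the length of that gadget. Put $M_d=M$ and $M_{i-1}=M_iF_in_i$. Let $\rho_i:\zo^{M_i}\to\zo^{M_{i-1}}$ be the random projection of this gadget with spread $F_i$, with independent coins at different levels. We set
\[ N=M_0,\qquad \Enc=\rho_1\circ\rho_2\circ\cdots\circ\rho_d. \]

Since $\lambda_i=\lambda_{i-1}\,g^{-4\cdot5^{i-1}}$, we have
\[ \log(F_in_i)=O(w_i^3\,g\,\lambda_i)=O\big(\lambda_{i-1}\,g^{1-5^{i-1}}\big). \]
This is $o(\lambda_{i-1})$ for $i\ge2$, and it is $O(\lambda_0)$ for $i=1$. Also $\lambda_i=o(\lambda_{i-1})$. Downward induction on $i$ now gives
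\begin{equation}\label{eq:lengths}
M_i\le\sqrt{F_i}\quad(1\le i\le d),\qquad \log N=O(\lambda_0)=O(u^5/g).
\end{equation}
The same estimates bound the sampling time.

\medskip\noindent\textbf{The satisfiable case.} Let $T_i$ be the set given by Lemma~\ref{lem:gadget} at level $i$. Decode a group at level $i$ by taking the OR, over all its blocks, of the bits in $T_i$. Let $\Dec$ be the composition of these $d$ decoders, which is again an OR of variables.

Each decoder maps an encoded $1$ to $1$, and each is monotone. So $\Dec$ is always correct on a $1$. On a $0$, it is correct unless, at some level $i$, one of the samples of $\D_0$ has a $1$ in $T_i$. One message bit uses $M_iF_i/M$ such samples at level $i$. By~\eqref{eq:lengths}, the probability of an error is at most
\[ \sum_{i=1}^d\frac{M_iF_i}{M}\cdot F_i^{-2}\le\frac1M\sum_{i=1}^dF_i^{-1/2}\le\frac d{M^2}. \]

\noindent\textbf{The unsatisfiable case.} Theorem~\ref{thm:switch} applies to $\rho_i$ with width $w_i$, with $K=16w_i^2$, and with depth bound $w_{i+1}$. Indeed, $M_i\le F_i$ by~\eqref{eq:lengths}, and $\sqrt{F_i}\ge2^{u^4/2}$, while $w_i$, $w_{i+1}$ and $\log F_i$ are polynomial in $u$.

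Reveal $\rho_1,\dots,\rho_d$ in this order. We maintain that after step $i$, every input and every gate $G$ of depth at most $i$ satisfies
\[ \DT(G\circ\rho_1\circ\cdots\circ\rho_i)<w_{i+1}. \]
This holds before the first step, because $w_1>1$. Suppose that it holds after step $i-1$. Inputs and gates of depth less than $i$ keep the property, because $\rho_i$ is a projection and $w_i\le w_{i+1}$. A gate of depth exactly $i$ is now an AND or an OR of decision trees of depth less than $w_i$. So either it or its negation is a width-$w_i$ DNF, and this DNF is independent of $\rho_i$. By Theorem~\ref{thm:switch} and~\eqref{eq:S2}, the gate fails the property with probability at most $S^{-2}$. Each gate is treated once, so the total failure probability is at most $1/S$. \qed

\section{Hardness of Learning}\label{sec:learning}

Both proofs follow one outline. From $\Phi$ we build a samplable distribution of labeled examples over $N$ variables. We run the supposed learner on it, rejecting $\Phi$ if the learner exceeds its time bound or outputs a hypothesis that is not of the allowed form. We then estimate the error of the hypothesis on fresh examples.

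Since $\log N\le u^5$, all of this takes time $2^{\polylog\nu}$. Since $u^5=g^{5^{d+1}}$, we have $(\log N)^c\le g^{1/5}$, and therefore
\begin{equation}\label{eq:size}
N^{(\log N)^c}\le S^{O(g^{-4/5})}=S^{o(1)}.
\end{equation}
Thus every allowed hypothesis is covered by Theorem~\ref{thm:encoding}. If the estimate separates the two cases with bounded error, then the self-reducibility of 3-SAT gives $\NP\subseteq\RQP$.

Our targets will have only negative literals. Complementing all variables makes them monotone and does not change the hypothesis classes.

\subsection{Proof of Theorem~\ref{thm:dnf}}

Let $m=k^2g$ and $Q=2^m$. Since $m=16u^2g$ and $u\ge g^5$, we have $2mQ\le2^{2m}\le M$. Index $2mQ$ of the message bits by triples $(r,j,b)\in[Q]\times[m]\times\zo$. For $z\in\zo^m$, let $y(z)$ be the message with
\[ y(z)_{r,j,b}=1\iff z_j\ne b, \]
and with all remaining bits $0$. To draw an example, choose $z$ uniformly, and output $\Enc(y(z))$ with the label $z_1\oplus\cdots\oplus z_m$. Each example uses fresh coins for $\Enc$.

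\medskip\noindent\textbf{The satisfiable case.} Consider
\[ f(x)=\bigvee_{r\in[Q]}\ \bigvee_{\substack{z'\in\zo^m\\ z'\text{ of odd weight}}}\ \bigwedge_{j=1}^m\neg\Dec\big(x^{r,j,z'_j}\big). \]
Because $\Dec$ is an OR of variables, $f$ is a DNF with only negative literals. It has at most $2^{2m}\le N$ terms.

If $z$ has even weight, then every $z'$ in the formula differs from $z$ at some $j$. The bit $y(z)_{r,j,z'_j}$ is then $1$ for all $r$, so $f(x)=0$. If $z$ has odd weight, then the term indexed by $(r,z)$ reads only encodings of $0$. It fails with probability at most $md/M^2\le\frac12$, independently for different $r$. So $f$ has error at most $2^{-Q}\le2^{-\nu}$.

The learner draws $2^{\polylog\nu}$ examples, so with probability $1-o(1)$ all of them are labeled according to $f$. With probability at least $2/3-o(1)$, it therefore returns a hypothesis whose error on our distribution is at most $\frac12-\gamma+2^{-\nu}$.

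\medskip\noindent\textbf{The unsatisfiable case.} Fix any allowed hypothesis $h$. The map $z\mapsto y(z)$ is a projection. So with probability at least $1-1/S$ over $\Enc$, every gate under the threshold is computed by a decision tree in $z$ of depth less than $k$. In that event, $h(\Enc(y(z)))$ is the sign of a polynomial in $z$ of degree less than $k$. By Fact~\ref{fact:abfr}, it disagrees with parity on a $\frac12-O(k/\sqrt m)=\frac12-O(g^{-1/2})$ fraction of the $z$. Hence $h$ has error at least $\frac12-o(1)$, and $O(1/\gamma^2)$ fresh examples separate the two cases.

If $h$ is an $\AC_d$ hypothesis, then in the same event it is itself a decision tree of depth less than $m$. Such a tree agrees with parity on exactly half of the inputs, so $h$ has error at least $\frac12-1/S$. For $\gamma=N^{-(\log N)^c}$, both $1/S$ and $2^{-\nu}$ are $o(\gamma)$ by~\eqref{eq:size}. Again $O(1/\gamma^2)$ examples suffice. \qed

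\subsection{Proof of Theorem~\ref{thm:agnostic}}

With probability $\frac12$, let $y=0^M$ and let the label be $1$. Otherwise, let $y$ be a uniformly random unit vector and let the label be $0$. The example is $\Enc(y)$.

If $\Phi$ is satisfiable, the conjunction $\bigwedge_{j=1}^M\neg\Dec(x^j)$ has error at most $d/M$.

Suppose that $\Phi$ is unsatisfiable. A decision tree of depth less than $k$ reads fewer than $k$ coordinates on input $0^M$. It gives the same answer on all but $k$ unit vectors, so its error is at least $\frac12-k/M$. By Theorem~\ref{thm:encoding}, every allowed hypothesis has error at least $\frac12-k/M-1/S$.

Finally, $\log M=u^4/2\ge\frac12(\log N)^{4/5}$, so $d/M$, $k/M$ and $1/S$ are all $o(\eps)$. The learner's guarantee therefore applies in the first case, and $O(1/\eps^2)$ fresh examples separate the two cases. \qed

\section{A Switching Lemma for Dominated Pairs}\label{sec:switch}

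In this section we prove Theorem~\ref{thm:switch}, and all symbols refer to its statement. Let $B=MF\le F^2$ be the number of blocks, and set
\[ p=\frac1{20Kw},\qquad t=3k\log F,\qquad s=2tw. \]

We choose the live blocks in two stages. First, form a set $L$ of \emph{candidates} by including each block independently with probability $p$. Then choose the live block of each group uniformly among its candidates, or uniformly in the whole group if it has none. By symmetry, this agrees with Definition~\ref{def:proj}.

For a set $Y$ of blocks, let $x^Y$ be the string that has $b_\beta$ in each block $\beta\in Y$ and $a_\beta$ elsewhere, and let $f(Y)=\varphi(x^Y)$. Then $\varphi(\rho(y))=f(Y)$, where $Y$ consists of the live blocks of the groups $j$ with $y_j=1$.

The proof has three steps. Section~\ref{sec:offers} shows that a fresh sample of $\D_0$ is almost as useful to a DNF as a sample of $\D_1$. Section~\ref{sec:certs} deduces that, after the first stage, $f$ has a small certificate at every small set $Y$. Section~\ref{sec:tree} uses the second stage to turn these certificates into a shallow tree.

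\subsection{Warm-up: trading $\D_1$ for $\D_0$}\label{sec:offers}

Fix a string $x$ with $\varphi(x)=0$ and a set $I$ of blocks. Suppose that each $\beta\in I$ \emph{offers} a set $O_\beta\subseteq\zo^n$. Call $Z\subseteq I$ \emph{useful} if $\varphi$ can be made true by overwriting each block $\beta\in Z$ of $x$ with a member of $O_\beta$. Useful sets are nonempty. We compare two distributions for an offer.
\begin{itemize}
\item A \emph{real offer} is a single sample of $\D_1$ with probability $p$, and is empty otherwise.
\item An \emph{ideal offer} is a single sample of $\D_0$ with probability $pK$, is all of $\zo^n$ with probability $pF^{-2}$, and is empty otherwise.
\end{itemize}

\begin{lemma}\label{lem:offers}
Let $\mathcal E$ be the event that there are $2t$ pairwise disjoint useful sets. The probability of $\mathcal E$ with independent real offers is at most its probability with independent ideal offers.
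\end{lemma}

\begin{proof}
We change the offers from real to ideal one block at a time. Consider a block $\beta$, and fix the offers of all other blocks. If $\mathcal E$ holds when $O_\beta$ is empty, then it holds for every $O_\beta$, and the change has no effect.

Otherwise, $\mathcal E$ holds exactly when there are $2t$ disjoint useful sets, one of which, $Z$, contains $\beta$. Consider all ways to choose the other $2t-1$ useful sets, the set $Z$, and offered strings for the blocks of $Z\setminus\{\beta\}$. None of these choices involves $O_\beta$. Each choice restricts $\varphi$ to a width-$w$ DNF in the contents of block $\beta$. Let $\psi$ be the OR of all these DNFs, which again has width $w$. Then $\mathcal E$ holds if and only if $O_\beta$ contains a string that satisfies $\psi$.

If $\psi$ is unsatisfiable, both probabilities are zero. If it is satisfiable, domination gives
\[ p\Pr_{\D_1}[\psi=1]\le pK\Pr_{\D_0}[\psi=1]+pF^{-2}. \]
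The two sides are the probabilities of $\mathcal E$ with a real and with an ideal offer at $\beta$.
\end{proof}

\subsection{Small certificates}\label{sec:certs}

\begin{lemma}\label{lem:certs}
With probability at least $1-2F^{-k}$ over the strings $a_\beta,b_\beta$ and the set $L$, the following holds. For every set $Y$ of fewer than $k$ blocks, there is a set $H(Y)$ of at most $s$ blocks such that
\[ f(Y\cup Z)=f(Y)\qquad\text{for all }Z\subseteq L\setminus(Y\cup H(Y)). \]
\end{lemma}

\begin{proof}
Fix $Y$. Call $Y$ \emph{bad} if $f(Y)=0$ and there are $2t$ pairwise disjoint sets $Z\subseteq L\setminus Y$ with $f(Y\cup Z)=1$. We first show that $Y$ is bad with probability at most $2\cdot2^{-t}$.

Let $I$ be the set of blocks outside $Y$. Let $\beta\in I$ offer $\{b_\beta\}$ if $\beta\in L$, and nothing otherwise. These are real offers, and they are independent of $x^Y$. The set $Y$ is bad exactly when $\varphi(x^Y)=0$ and $\mathcal E$ holds for $x=x^Y$. By Lemma~\ref{lem:offers}, applied for each value of $x^Y$, it suffices to bound the probability of this event with ideal offers.

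Let $J\subseteq I$ be the set of blocks whose ideal offer is a single sample of $\D_0$, and call that sample $a'_\beta$. If $\mathcal E$ holds, then either at least $t$ blocks offer all of $\zo^n$, or there are $t$ disjoint useful subsets of $J$. The first event has probability at most $(BpF^{-2})^t\le2^{-t}$.

For the second event, we use the fact that $a_\beta$ and $a'_\beta$ have the same distribution. For each $\beta\in I$, draw two independent strings $\alpha^0_\beta,\alpha^1_\beta\sim\D_0$ and a uniform bit $v_\beta$, and put
\[ a_\beta=\alpha_\beta^{v_\beta},\qquad a'_\beta=\alpha_\beta^{1-v_\beta}. \]
Condition on these pairs of strings and on the strings $b_\beta$ for $\beta\in Y$. Now $x^Y$ is a projection of $v$, so $\varphi(x^Y)$ is a width-$w$ DNF $\chi(v)$. Leave the bits in $J$ free and fix the other bits of $v$. This is a standard random restriction that leaves each bit free with probability $pK$.

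If $\chi(v)=0$ and there are $t$ disjoint useful subsets of $J$, then flipping any one of them changes the restricted function. That function then has decision tree depth at least $t$. By Fact~\ref{fact:hastad}, this has probability at most $(10pKw)^t=2^{-t}$, which proves the claim about $Y$.

There are at most $B^k\le F^{2k}$ sets of fewer than $k$ blocks, and $2^{-t}=F^{-3k}$. So with probability at least $1-2F^{-k}$, none of them is bad. Assume this.

If $f(Y)=1$, let $H(Y)$ be the set of at most $w$ blocks mentioned by some satisfied term. Changing other blocks keeps that term satisfied.

If $f(Y)=0$, take a maximal family of pairwise disjoint sets $Z\subseteq L\setminus Y$ with $|Z|\le w$ and $f(Y\cup Z)=1$. Let $H(Y)$ be its union, which has size at most $2tw=s$. Suppose that some $Z\subseteq L\setminus(Y\cup H(Y))$ had $f(Y\cup Z)=1$. The blocks of $Z$ mentioned by a satisfied term would form a nonempty set that could be added to the family, contradicting maximality.
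\end{proof}

\subsection{Proof of Theorem~\ref{thm:switch}}\label{sec:tree}

By Fact~\ref{fact:chernoff}, the probability that some group has fewer than $pF/2$ candidates is at most $M\exp(-pF/8)$. The assumption on $F$ gives $pF/8\ge2k\log F$, so this is at most $F^{-k}$.

Fix the strings $a_\beta,b_\beta$ and the set $L$ so that every group has at least $pF/2$ candidates and the conclusion of Lemma~\ref{lem:certs} holds. Fix the sets $H(Y)$ as well. Only the choice of live blocks remains random, and all live blocks lie in $L$. To \emph{query} a live block means to read the variable $y_j$ of its group. Consider the following procedure, stopped if it ever makes a $k$-th query.

\begin{framed}
\begin{enumerate}
\item Set $Y=\varnothing$.
\item While $H(Y)$ contains a live block that has not been queried, query the first such block, and add it to $Y$ if the answer is $1$.
\item Output $f(Y)$.
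\end{enumerate}
\end{framed}

When the procedure reaches step 3, its output is correct. Indeed, $\rho(y)=x^{Y\cup Z}$, where $Z$ is the set of unqueried live blocks whose variable is $1$. This set lies in $L\setminus(Y\cup H(Y))$, so $f(Y\cup Z)=f(Y)$. Hence $\DT(\varphi\circ\rho)<k$, unless the procedure makes $k$ queries on some input.

In that case there are distinct live blocks $\beta_1,\dots,\beta_k$ and answers $c_1,\dots,c_k\in\zo$ with
\[ \beta_j\in H\big(\{\beta_i:i<j,\ c_i=1\}\big)\qquad\text{for all }j\le k. \]
At most $(2s)^k$ sequences of distinct blocks and answers satisfy this condition, and the collection of such sequences does not depend on which blocks are live. Any $k$ distinct blocks are all live with probability at most $(2/(pF))^k$. So the procedure makes $k$ queries on some input with probability at most
\[ \Big(\frac{4s}{pF}\Big)^k=\Big(\frac{480\,Kw^2k\log F}{F}\Big)^k\le\frac12F^{-k/2}. \]
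The total failure probability is at most $\frac12F^{-k/2}+3F^{-k}\le F^{-k/2}$. \qed

\section{Conclusion}

We have shown that learning DNFs remains hard, under a worst-case assumption about $\NP$, when the learner may output circuits of any constant depth with a threshold gate on top. We conjecture that, for polynomial-time learners, the assumption can be weakened to $\NP\ne\RP$.

The obstacle is the union bound in Section~\ref{sec:encoding}. Each gadget must have error smaller than the inverse of the length produced by the outer levels, which is in general at least polynomial in $\nu$. With Fact~\ref{fact:pcp}, so small an error costs quasipolynomial size. The natural route is to use two-prover games of polynomial size with polynomially small soundness.

It would also be interesting to rule out hypotheses of subexponential size, or hypotheses with parity gates. The first would follow the same outline if one had gadgets that are dominated up to a width polynomial in their length. The second seems to need a substitute for Theorem~\ref{thm:switch}.

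\appendix
\section{Standard tools}

\begin{fact}[H{\aa}stad's switching lemma~\cite{Has86}; see~{\cite[Chapter 4]{OD14}}]\label{fact:hastad}
Let $\chi$ be a width-$w$ DNF. Independently, leave each variable free with probability $q$ and otherwise fix it to a uniform bit. For every $t\ge1$, the restricted function has decision tree depth at least $t$ with probability at most $(10qw)^t$.
\end{fact}

\begin{fact}[\cite{ABFR94}]\label{fact:abfr}
Let $P$ be a real polynomial on $\zo^m$ of degree at most $k$, where $1\le k<m$. The predicate $P(z)>0$ disagrees with parity on at least
\[ \sum_{i\le\lfloor(m-k-1)/2\rfloor}\binom mi\ \ge\ \Big(\frac12-O\Big(\frac k{\sqrt m}\Big)\Big)2^m \]
inputs.
\end{fact}

\begin{fact}[Chernoff bound]\label{fact:chernoff}
A binomial random variable with mean $\mu$ is smaller than $\mu/2$ with probability at most $\exp(-\mu/8)$.
\end{fact}

\end{document}
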